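\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\e}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Pf}[1]{\medskip\noindent\textbf{Proof of #1.}}
\newcommand{\Step}[1]{\smallskip\noindent\emph{#1}}

\begin{document}

\title{Travelling Triple Junctions of Gradient Diffusion Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the two-dimensional travelling waves of $u_t=\Delta u-\nabla W(u)$, that is, the bounded solutions $U:\R^2\to\R^N$ of
\[
\Delta U-\nabla W(U)=-c\,U_x ,
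\]
for potentials whose wells have unequal depths. We prove that every wave which is faster than all planar fronts, and has a pure phase in some sector ahead of it, resolves at infinity into finitely many pure phases separated by planar fronts. No minimality, monotonicity or symmetry is assumed. Conversely, every converging family of planar fronts forms the leading part of such a wave. For triple-well potentials this gives travelling triple junctions on the whole plane whenever the highest well is connected to the other two, with no restriction on the size of the differences in depth. Under a variational criterion we also obtain a junction with a selected speed, at which one front splits into two.
\end{abstract}

\maketitle

\section{Introduction}

Let $W$ be a smooth potential on $\R^N$, $N\ge1$, with several wells of \emph{unequal depth}. We look for bounded solutions of
\begin{equation}\label{TW}
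\Delta U-\nabla W(U)=-c\,U_x,\qquad U=U(x,y):\R^2\to\R^N,\quad c>0 .
\end{equation}
These are the profiles of the travelling waves $U(x-ct,y)$ of the system $u_t=\Delta u-\nabla W(u)$. The wells represent the phases of a material. Two phases are separated by a \emph{planar front}, which has normal speed $\kappa$ and a profile solving
\begin{equation}\label{ODE}
u''+\kappa u'=\nabla W(u).
\end{equation}
Three phases meet at a \emph{triple junction}. When the depths differ the junction should move, and it should be described by a solution of \eqref{TW} that looks at infinity like three planar fronts issuing from a point. We construct such solutions. We also show that this picture, finitely many fronts arranged along rays, is forced on every sufficiently fast wave that has a pure phase ahead of it.

The one-dimensional problem is well developed. Alikakos and Katzourakis \cite{AK} obtained fronts by minimizing an exponentially weighted action, an idea going back to Fife and McLeod \cite{FM}, and characterized their speed variationally. Other existence theorems are due to Lucia, Muratov and Novaga \cite{LMN}, Risler \cite{R1}, and Chen and Liang \cite{CL}. For generic potentials, Risler \cite{R2} proved that bistable solutions of the parabolic system on the line resolve into fronts and standing patterns.

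For wells of \emph{equal} depth and $c=0$, triple junctions were constructed by Bronsard, Gui and Schatzman \cite{BGS} under symmetry, and by Alikakos and Geng \cite{AG} and Sandier and Sternberg \cite{SS} without it. Much less is known for $c>0$. Chen, Chien and Huang \cite{CCH} found three-phase waves in a strip for a class of symmetric potentials. Oliver-Bonafoux \cite{OB} constructed waves in the plane that join two standing connections between the same two wells. Haragus and Scheel \cite{HS} treated almost flat corners on a single front. Curved fronts of scalar equations have been constructed and classified by means of the comparison principle \cite{NT,HMR,Wa}, which is not available here. To our knowledge, neither a travelling triple junction on the whole plane nor a structure theorem for \eqref{TW} was known.

Let $c^*$ be the largest speed of a planar front. Our results are as follows.
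\begin{enumerate}
\item[(A)] \emph{Structure} (Theorem \ref{fan}). Let $c>c^*$, and suppose that $U$ converges to a well in a sector around the positive $x$-axis, however narrow. Then finitely many rays divide the plane into sectors in which $U$ converges to wells. Along the negative $x$-axis $U$ is asymptotic to stationary solutions, and along the other rays to planar fronts. Nothing else is assumed about $U$, and the fronts may be unstable or degenerate.
\item[(B)] \emph{Existence} (Theorem \ref{incoming}). Any finite chain of fronts that run into one another is the leading part of a solution of \eqref{TW}, for every $c$ above a variational threshold.
\item[(C)] \emph{Triple junctions} (Theorems \ref{junction} and \ref{selected}). A triple-well potential whose wells are not all at the same level has a travelling triple junction if and only if its highest well is connected to each of the other two. Junctions at which two fronts merge then exist for all large speeds. Under a strict inequality between variational speeds there is also a junction at which one front splits into two. It has zero relative action and a selected speed, as do the fronts of \cite{AK}.
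\end{enumerate}

The difficulty lies in the wake. The weight $e^{cx}$ gives no information as $x\to-\infty$, and the cross-section is unbounded, so that infinite energy is dissipated there. We therefore do not use the weight $e^{cx}$ alone. Equation \eqref{TW} has a monotone weighted Hamiltonian on \emph{every oblique family of parallel lines}, the weight being given by the normal speed. Tilting the lines slightly one way makes the Hamiltonian nonnegative, and tilting them the other way makes it nonpositive. This yields a Liouville theorem: a wave that tends to a well in an oblique half-plane is planar. Comparing weighted energies in nearby frames is an idea of Risler and of Gallay and Risler \cite{R1,GR} for the parabolic problem on the line. Unweighted Hamiltonian identities for elliptic equations are due to Gui \cite{Gui}.

The Liouville theorem then replaces the comparison principle. It says that, far from the origin, the boundary of a phase can be touched by a long segment only if the segment has the slope of a planar front. By Sard's theorem almost every slope is excluded, and this forces the boundary to be asymptotically straight.

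In Sec.\ 2 we state the hypotheses and show that the front speeds form a null set. Sec.\ 3 contains the Liouville theorem and Sec.\ 4 the structure theorem. In Sec.\ 5 we introduce the action relative to a front, and in Sec.\ 6 we minimize it to obtain waves with prescribed incoming fronts. Triple junctions are the subject of Sec.\ 7. In the Appendix we verify the criterion for a selected speed when the depths are nearly equal, and relate it to Young's law.

\section{Planar Fronts and Their Speeds}

A \emph{front invading} a critical point $a$ is a bounded nonconstant solution of \eqref{ODE} with $\kappa>0$ and $u(+\infty)=a$. Throughout the paper we assume:
\begin{equation}\tag{h}\label{h}
\begin{array}{l}
\text{$W\in C^\infty(\R^N)$, and $\nabla W(u)\cdot u>0$ for $|u|\ge M$. A finite set $\A$ of}\\
\text{nondegenerate local minima, the \emph{wells}, is given. Every front}\\
\text{invading a well converges to a well at $-\infty$.}
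\end{array}
\end{equation}
We say that the front \emph{leaves behind} the well $u(-\infty)$. Solutions of \eqref{ODE} satisfy
\begin{equation}\label{ham}
\big(W(u)-\tfrac12|u'|^2\big)'=\kappa|u'|^2 ,
\end{equation}
so at $-\infty$ a front approaches critical points strictly below the one it invades. Hence the last requirement of \eqref{h} holds if every critical point lying below a well is itself a well. It is also a generic property when $\A$ is the set of all local minima \cite{JR}. A \emph{connection} is a solution of \eqref{ODE}, with $\kappa$ of any sign, joining two different wells.

Write $z=(x,y)$. By the maximum principle, bounded solutions of \eqref{TW} satisfy $|U|<M$. Their derivatives are then uniformly bounded, so their translates are precompact in $C^2_{\rm loc}$. Fix $r,\mu>0$ such that the closed balls $\bar B_{2r}(a)$, $a\in\A$, are disjoint and $D^2W\ge\mu I$ on them. Wherever $|U-a|\le r$, the function $\rho=|U-a|^2$ satisfies
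\begin{equation}\label{sub}
\Delta\rho+c\rho_x\ge2\mu\rho .
\end{equation}
Comparison with $\cosh\e x+\cosh\e y$ and interior estimates give the following.

\begin{lemma}\label{decay}\textbf{(Exponential decay)}
There are $C,\e_0>0$ such that, if a bounded solution satisfies $|U-a|\le r$ in a disc of radius $R$, then $|U-a|+|\nabla U|+|D^2U|\le Ce^{-\e_0R}$ at its centre. In particular, an entire solution with $|U-a|\le r$ is constant.
\end{lemma}

For $a\in\A$ and $w\in a+C_c^\infty(\R)$ set
\[
E_\kappa(w)=\int_\R\Big\{\tfrac12|w'|^2+W(w)-W(a)\Big\}e^{\kappa s}ds,
\]
\[
c_a=\inf\{\kappa>0:\ E_\kappa\ge0\},\qquad c^*=\max_{a\in\A}c_a .
\]
Rescaling $s$ shows that, for $c>c_a$,
\begin{equation}\label{coer1}
E_c(w)\ge\frac12\Big(1-\frac{c_a^2}{c^2}\Big)\int_\R|w'|^2e^{cs}ds .
\end{equation}
By density this extends to bounded $w$ with $w-a\in H^1(\R,e^{cs}ds)$.

We shall often use two elementary facts. One is Hardy's inequality $\int|\phi'|^2e^{\kappa s}\ge\frac{\kappa^2}4\int|\phi|^2e^{\kappa s}$. The other is that \emph{projection} onto a ball $\{|u|\le M'\}$, $M'\ge M$, increases neither $W$ nor the modulus of any directional derivative. If $D^2W\ge-\Lambda I$ on $\{|u|\le M\}$, with $\Lambda\ge0$, they give $c^*\le2\sqrt\Lambda$.

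If $c_a>0$, there is a front invading $a$ with speed $c_a$ on which $E_{c_a}$ attains its minimum $0$; see \cite{LMN,CL}, and \cite{AK} under geometric hypotheses. We use this only in the Appendix. That no front invading $a$ is faster is a special case of Theorem \ref{half}(b) below.

\begin{lemma}\label{sard}\textbf{(The speeds form a null set)}
The set of speeds of fronts invading wells has Lebesgue measure zero.
\end{lemma}

\Pf{Lemma \ref{sard}}
Fix wells $a\ne b$. They are hyperbolic equilibria of \eqref{ODE}, with $N$-dimensional stable and unstable manifolds depending smoothly on $\kappa$. Thus the solutions tending to $a$ at $+\infty$ are covered by countably many smooth families $u^+(s;\kappa,\xi)$, $\xi\in\R^N$. Likewise, those tending to $b$ at $-\infty$ are covered by families $u^-(s;\kappa,\zeta)$. Fronts are the zeros of the maps
\[
\Phi(\kappa,\xi,\zeta)=\big(u^+-u^-,\ \partial_su^+-\partial_su^-\big)\big|_{s=0}.
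\]
We claim that $\ker D\Phi\subset\ker d\kappa$ at each zero. Otherwise, differentiating along a kernel vector with $d\kappa=1$, we obtain a solution of
\[
\phi''+\kappa\phi'-D^2W(u)\phi=-u'
\]
with $\phi$ and $\phi'$ bounded on $\R$, where $u$ is the front. Then
\[
\big(e^{\kappa s}(\phi'\cdot u'-\phi\cdot u'')\big)'=-e^{\kappa s}|u'|^2 .
\]
The stable exponents at $a$ are smaller than $-\kappa$, so the bracket on the left vanishes at both ends. This contradicts $u'\not\equiv0$.

Near a zero where $D\Phi$ has rank $k$, choose $k$ components of $\Phi$ with independent differentials. Their common zero set is a smooth manifold $S$. At each nearby zero of $\Phi$ of rank $k$, the tangent space of $S$ is $\ker D\Phi$, so the point is critical for $\kappa|_S$. Countably many such manifolds suffice, and Sard's theorem concludes the proof. \qed

\section{The Half-Plane Theorem}

From now on $s=n\cdot z$ and $t=\tau\cdot z$ denote space coordinates in an orthonormal frame $(n,\tau)$. If $(c,0)=\kappa n-\gamma\tau$, then \eqref{TW} reads
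\begin{equation}\label{rot}
U_{ss}+U_{tt}+\kappa U_s-\gamma U_t=\nabla W(U).
\end{equation}
Given a well $a$, define
\begin{equation}\label{H}
H(t)=\int_\R\Big\{\tfrac12|U_s|^2-\tfrac12|U_t|^2+W(U)-W(a)\Big\}e^{\kappa s}ds .
\end{equation}
Whenever $U-a$ decays enough to justify one integration by parts, \eqref{rot} gives
\begin{equation}\label{mono}
H'(t)=-\gamma\int_\R|U_t|^2e^{\kappa s}ds .
\end{equation}

\begin{theorem}\label{half}\textbf{(Half-plane theorem)}
Let $U$ be a bounded solution of \eqref{TW}, let $a\in\A$, and let $n=(n_1,n_2)$ be a unit vector with $n_1>0$. Suppose that for every $\eta>0$ there is $C_\eta$ such that
\[
|U-a|\le r\quad\text{in }\{s>\eta|t|+C_\eta\}.
\]
\begin{enumerate}
\item[(a)] If $n_1<1$, then $U=u(n\cdot z)$, where $u\equiv a$ or $u$ is a front invading $a$ with speed $cn_1$.
\item[(b)] If $n_1=1$ and $c>c_a$, then $U\equiv a$.
\end{enumerate}
\end{theorem}

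\Pf{Theorem \ref{half}}
Here $\kappa=cn_1>0$. Orient $\tau$ so that $\gamma\ge0$, and fix $\lambda>\kappa$ with $\lambda(\lambda-\kappa)<2\mu$. For small $\eta$, the functions $e^{-\lambda s\pm\eta t}$ are supersolutions for \eqref{sub}. A multiple of their sum dominates the bounded function $\rho$ on the boundary of a wedge $\{\lambda s>\eta|t|+C\}$ in which $|U-a|\le r$. It therefore dominates $\rho$ in the wedge. With interior estimates we get, for every $\eta>0$,
\begin{equation}\label{tail}
|U-a|^2+|\nabla U|^2+|D^2U|^2\le C_\eta\min\{1,e^{-\lambda s+\eta|t|}\}.
\end{equation}

(a) Now $\gamma>0$. For small $\delta$ consider the frame
\[
n_\delta=n\cos\delta+\tau\sin\delta,\qquad\tau_\delta=\tau\cos\delta-n\sin\delta,
\]
with coordinates $(s',t')$, constants $\kappa_\delta,\gamma_\delta>0$ and Hamiltonian $H_\delta$. We have $s=s'\cos\delta-t'\sin\delta$ and $|t|\le|s'|+|t'|$. By \eqref{tail}, the integrand of $H_\delta(t')$ is at most
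\[
C_\eta\,e^{\kappa_\delta s'}\min\big\{1,\ \exp\big(-\lambda s'\cos\delta+\eta|s'|+\lambda t'\sin\delta+\eta|t'|\big)\big\}
\]
in modulus. For small $\delta$ and $\eta$ we have $\kappa_\delta<\lambda\cos\delta-\eta$. Hence $H_\delta(t')$ is finite, continuous in $\delta$, and nonincreasing in $t'$ by \eqref{mono}.

If $\delta\neq0$, take $\eta<\lambda|\sin\delta|$. Dominated convergence shows that $H_\delta(t')\to0$ as $\delta t'\to-\infty$. Consequently $H_\delta\le0$ for $\delta>0$, and $H_\delta\ge0$ for $\delta<0$. Letting $\delta\to0$ gives $H_0\equiv0$, and then $U_t\equiv0$ by \eqref{mono}. Since $U\to a$ as $s\to+\infty$, assertion (a) follows.

(b) Let $P(y)=\int_\R U_x\cdot U_y\,e^{cx}dx$. By \eqref{tail}, $|P(y)|\le C_\eta e^{\eta|y|}$ for every $\eta>0$. Using \eqref{TW} and then \eqref{coer1}, we find $\delta>0$ such that
\[
P'(y)=-c\int_\R\Big\{\tfrac12|\nabla U|^2+W(U)-W(a)\Big\}e^{cx}dx\le-\delta\int_\R|\nabla U|^2e^{cx}dx .
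\]
In particular $P'\le-2\delta|P|$. If $P$ were nonzero somewhere, it would grow exponentially in one direction. So $P\equiv0$, and $\nabla U\equiv0$. \qed

\section{Resolution into Planar Fronts}

We say that $U$ \emph{tends to $a$ in the sector} $(\alpha,\beta)$ if $U(Re^{i\theta})\to a$ as $R\to\infty$, locally uniformly in $\theta\in(\alpha,\beta)$. A \emph{limit of $U$ along} a sequence $z_k$ is a $C^2_{\rm loc}$ limit of a subsequence of $U(z_k+\cdot)$. It is a limit \emph{in the direction} $\theta$ if $|z_k|\to\infty$ and $z_k/|z_k|\to e^{i\theta}$. For $0<|\theta|<\pi$, a \emph{planar front along} $\theta$ is a solution $u(n\cdot z)$, where $n\perp e^{i\theta}$, $n_1>0$, and $u$ is a front invading a well. Its speed is necessarily $c|\sin\theta|$.

\begin{theorem}\label{fan}\textbf{(Structure at infinity)}
Assume \eqref{h} and $c>c^*$. Let $U$ be a bounded solution of \eqref{TW} that tends to a well $b_0$ in some open sector containing a direction $\theta_0\in(0,\pi)$. Then there are $k\ge0$, angles $\theta_0<\theta_1<\dots<\theta_k<\theta_{k+1}=\pi$, and wells with $W(b_0)>W(b_1)>\dots>W(b_k)$, such that:
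\begin{enumerate}
\item[(i)] $U$ tends to $b_j$ in the sector $(\theta_j,\theta_{j+1})$, for $0\le j\le k$.
\item[(ii)] For $1\le j\le k$ we have $\theta_j\ne\pi/2$, and every limit in the direction $\theta_j$ is a well or a planar front along $\theta_j$. One of these limits is a front that invades $b_{j-1}$ and leaves behind a well no lower than $b_j$.
\end{enumerate}
The mirror statement holds in the lower half-plane. If the hypothesis holds in both half-planes, and $b^+,b^-$ denote the last wells on the two sides, then:
\begin{enumerate}
\item[(iii)] $W(b^+)=W(b^-)$, and every limit in the direction $\pi$ is a function of $y$ alone, solving $u''=\nabla W(u)$.
\end{enumerate}
\end{theorem}

The wording of (ii) allows for several fronts of equal speed following one another along the same ray. We shall find the fronts one at a time, moving to the left along horizontal lines. It is convenient to label a direction $\theta\in(0,\pi)$ by its \emph{slope} $q=\cot\theta$. A planar front of slope $q$ is then a function of $x-qy$.

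\begin{definition}
A \emph{track of slope $q$} is a continuous function $\Gamma:[0,\infty)\to\R$ with two properties.
\begin{enumerate}
\item[(T1)] For every $\eta>0$ there is $C_\eta$ such that, for all $y,y'\ge0$,
\[
|\Gamma(y')-\Gamma(y)-q(y'-y)|\le\eta|y'-y|+C_\eta .
\]
\item[(T2)] Every limit $V$ of $U$ along points $(\Gamma(y_k),y_k)$, $y_k\to\infty$, is a well or a planar front of slope $q$.
\end{enumerate}
For such $V$ let $V_-=V(-\infty,0)\in\A$. The \emph{level} of the track is the largest of the values $W(V_-)$. We write $\A_m$ for the set of wells with $W=m$.
\end{definition}

\begin{proposition}\label{next}\textbf{(The next track)}
Let $c>c^*$, and let $\Gamma$ be a track of slope $q$ and level $m$. There is $L>0$ for which one of the following holds.
\begin{enumerate}
\item[(a)] For every $p\in\R$, we have $\dist(U,\A_m)<r$ when $py\le x\le\Gamma(y)-L$ and $y$ is large.
\item[(b)] There is a track $\Gamma'$ of slope $q'\le q$ and level less than $m$, such that $\dist(U,\A_m)<r$ when $\Gamma'(y)+L\le x\le\Gamma(y)-L$ and $y$ is large. If $q'<q$, then $q'\ne0$, and every limit along $\Gamma'$ is a front invading the well near which $U$ stays in this region.
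\end{enumerate}
\end{proposition}

\Pf{Proposition \ref{next}}
\Step{Step 1. The boundary of the phase.}
The limits along $\Gamma$ form a compact set $\Omega\subset C^2_{\rm loc}$. For $V\in\Omega$, let $h_V(x)=(W(V)-\frac12|\nabla V|^2)(x,0)$. By \eqref{ham}, $h_V'=c|V_x|^2$ and $h_V(-\infty)=W(V_-)\le m$. Hence
\[
\Omega_m=\{V\in\Omega:W(V_-)=m\}=\{V\in\Omega:h_V\ge m\}
\]
is compact. By Dini's theorem, $\int_{-\infty}^{-\ell}|V_x(x,0)|^2dx\to0$ as $\ell\to\infty$, uniformly on $\Omega_m$. The derivative bounds and the equation then give $\nabla W(V(x,0))\to0$ uniformly as $x\to-\infty$. Since $\nabla W\ne0$ on the spheres $|u-a|=r/2$, there is $L$ such that
\begin{equation}\label{L}
|V(x,0)-V_-|\le r/2\qquad\text{for }x\le-L,\ V\in\Omega_m .
\end{equation}
Define
\[
X(y)=\sup\{x\le\Gamma(y)-L:\ \dist(U(x,y),\A_m)\ge r\}\in[-\infty,\infty).
\]
This function is upper semicontinuous, and the supremum is attained when it is finite.

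Let $y_k\to\infty$ with $X(y_k)$ finite, and let $V$ be a limit along $(X(y_k),y_k)$. Then $\dist(V(0),\A_m)\ge r$. After extraction we are in one of two cases.

\emph{Near case: $\Gamma(y_k)-X(y_k)$ converges.} Then $V$ is a translate of an element of $\Omega$, and $W(V_-)<m$ by \eqref{L}. So $\dist(V,\A_m)>r$ in a half-plane $\{x-qy\le-\ell\}$, $\ell\ge0$. Fix $h\in\R$ and $\eta>0$. By (T1), the number $X(y_k)+qh-\eta|h|-C_\eta-\ell$ does not exceed $\Gamma(y_k+h)-L$. Therefore, for large $k$,
\begin{equation}\label{near}
X(y_k+h)-X(y_k)\ge qh-\eta|h|-C_\eta-\ell .
\end{equation}

\emph{Far case: $\Gamma(y_k)-X(y_k)\to\infty$.} Suppose in addition that, for some $p$, each $\eta>0$ has a constant $C_\eta$ with
\begin{equation}\label{far}
\limsup_{k\to\infty}\big(X(y_k+h)-X(y_k)\big)\le ph+\eta|h|+C_\eta\qquad\text{for all }h .
\end{equation}
Then $\dist(V,\A_m)\le r$ in each wedge $\{x>py+\eta|y|+C_\eta\}$. The union of these wedges is connected, so $V$ is close to a single well there. Since $V$ differs from that well at the origin, Theorem \ref{half} shows that $p\ne0$ and that $V$ is a planar front of slope $p$ invading a well of $\A_m$. In particular $W(V_-)<m$.

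\Step{Step 2. No touching.}
Call $p$ \emph{admissible} if $p\ne q$ and there is no planar front of slope $p$. By Lemma \ref{sard}, almost every $p$ is admissible. Put $F_p(y)=X(y)-py$.

We claim that for admissible $p$ there is $R_p$ such that no $y\ge R_p$ satisfies
\[
-\infty<F_p(y)=\max_{[y-R_p,\,y+R_p]}F_p .
\]
Otherwise there are $y_k\ge k$ with $X(y_k)$ finite and $X(y_k+h)-X(y_k)\le ph$ for $|h|\le k$. In the near case this contradicts \eqref{near}, if we take $\eta<|p-q|$ and $h$ large with the sign of $q-p$. In the far case \eqref{far} holds, and produces a planar front of slope $p$. This proves the claim.

Let $R\ge R_p$, and let $M_j$ be the maximum of $F_p$ on the block $[jR,(j+1)R]$. By the claim, $M_j<\max\{M_{j-1},M_{j+1}\}$ whenever $j\ge1$ and $M_j$ is finite. Hence the sequence $M_j$ is either nonincreasing, or eventually finite and increasing. Define
\[
q'=\inf\{p\in\R:\ F_p\text{ is bounded above}\}.
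\]
Since $X\le\Gamma$, we have $q'\le q$. If $q'=-\infty$, then (a) holds, so assume that $q'$ is finite. For $p<q'$ the function $F_p$ is unbounded above, while for $p>q'$ it tends to $-\infty$. Thus, for admissible $p$ and every $R\ge R_p$,
\begin{equation}\label{blocks}
\text{$M_j$ is eventually increasing if $p<q'$, and nonincreasing if $p>q'$.}
\end{equation}

\Step{Step 3. Construction of $\Gamma'$.}
Fix admissible $p_-<q'<p_+$ and $R\ge R_{p_\pm}$. Let $y_j$ maximize $X$ on $[jR,(j+1)R]$. By \eqref{blocks} for $p_\pm$, the values $X(y_j)$ are eventually finite and have bounded increments. Let $\Gamma'$ be piecewise linear, with $\Gamma'(jR)=X(y_j)$ for large $j$. Then $\Gamma'$ is Lipschitz and, for large $y$ and $j$,
\begin{equation}\label{env}
X(y)\le\Gamma'(y)+C,\qquad|\Gamma'(y_j)-X(y_j)|\le C .
\end{equation}

Now let $p\neq q'$ be any admissible slope, and use blocks of length $\max\{R_p,2R\}$. Each distant block contains some $y_j$. By \eqref{env}, the maximum of $F_p$ on such a block differs from $\Gamma'(y)-py$, for $y$ in the block, by a constant depending only on $p$. So \eqref{blocks} gives, for $0\le y\le y'$,
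\[
\begin{aligned}
\Gamma'(y')-\Gamma'(y)&\ge p(y'-y)-C_p&&\text{if }p<q',\\
\Gamma'(y')-\Gamma'(y)&\le p(y'-y)+C_p&&\text{if }p>q'.
\end{aligned}
\]
As admissible slopes are dense, $\Gamma'$ satisfies (T1) with slope $q'$.

Every limit along $\Gamma'$ is a translate of a limit $V$ along the points $(X(y_j),y_j)$. By \eqref{env} and (T1), these points satisfy \eqref{far} with $p=q'$. In the far case, $q'\neq0$ and $V$ is a planar front of slope $q'$. The near case can occur only if $q'=q$, and then $V$ is a well or a planar front of this slope. In both cases $W(V_-)<m$. Hence $\Gamma'$ is a track of level less than $m$.

The bound on $\dist(U,\A_m)$ in (b) follows from \eqref{env}, after increasing $L$. If $q'<q$, only the far case occurs. The region between the two tracks is then connected for large $y$, which identifies the invaded well. \qed

\begin{proposition}\label{wake}\textbf{(The centre of the wake)}
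Let $U$ be a bounded solution of \eqref{TW} that tends to wells $b^+$ and $b^-$ in the sectors $(\pi-\alpha,\pi)$ and $(-\pi,-\pi+\alpha)$. Then $W(b^+)=W(b^-)$, and $\int_K|U_x|^2<\infty$ for some cone $K=\{|y|\le-\beta x\}$, $\beta>0$. If $b^\pm$ are global minima of $W$, then also
\begin{equation}\label{slice}
\sup_{\ell>0}\int_{K\cap\{\ell<-x<\ell+1\}}\Big\{\tfrac12|\nabla U|^2+W(U)-\min W\Big\}<\infty .
\end{equation}
\end{proposition}

\Pf{Proposition \ref{wake}}
Take $\beta$ small compared with $\alpha$. Let $\tilde U=U$ in $K$ and $\tilde U=b^\pm$ for $\pm y\ge\beta|x|+1$. For $x\le-1$, interpolate with a cut-off function in the two strips in between. By Lemma \ref{decay}, $\tilde U$ solves \eqref{TW} in $\{x<-1\}$ up to an error that is supported in these strips and is $O(e^{-\e|z|})$ for some $\e>0$.

For small $\kappa\ge0$ take $n=(\kappa/c,\sqrt{1-\kappa^2/c^2})$ and $\tau=(-n_2,n_1)$, so that $\gamma=cn_2$. Let $H_\kappa$ be the Hamiltonian \eqref{H} of $\tilde U$ with $a=b^+$. It is defined for $\kappa>0$, and also for $\kappa=0$ if the two depths agree. For $t\ge t_0$, the line of integration meets $\{|y|\le\beta|x|+1\}$ only where $x<-1$ and $|s|\le t$. Hence, uniformly in small $\kappa$,
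\begin{equation}\label{almost}
H_\kappa'(t)=-\gamma\int_\R|\tilde U_t|^2e^{\kappa s}ds+O(e^{-\e t/2}).
\end{equation}

Fix a small $\kappa>0$. We claim that $H_\kappa(t)\to0$ as $t\to\infty$. For each $s$ the integrand tends to $0$, because $\tau$ points into the upper sector. For $s\le0$ it is bounded by $Ce^{\kappa s}$. For $s\ge0$ we have $y\ge s/2$. If moreover $y\le\beta|x|+1$ and $t$ is large, then $|U-b^+|\le r$ in the disc of radius $y/2$ about the point. By Lemma \ref{decay} the integrand is then at most $Ce^{(\kappa-\e_0/2)s}$. Dominated convergence proves the claim.

It follows from \eqref{almost} that $H_\kappa(t)\ge-C$ for $t\ge t_0$, uniformly in $\kappa$. On the other hand, for fixed $t$,
\[
H_\kappa(t)=\frac{W(b^-)-W(b^+)}{\kappa}+O(1)\qquad\text{as }\kappa\to0 .
\]
So $W(b^-)\ge W(b^+)$, and equality holds by symmetry. Now $H_0=\lim_{\kappa\to0}H_\kappa\ge-C$. By \eqref{almost} with $\kappa=0$ and $t=-x$, the function $H_0$ is bounded and $\int_K|U_x|^2<\infty$. These two facts give \eqref{slice}. \qed

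\Pf{Theorem \ref{fan}}
The function $\Gamma_0(y)=y\cot\theta_0$ is a track of level $W(b_0)$. Apply Proposition \ref{next} repeatedly. The levels decrease strictly, so alternative (a) is reached after finitely many steps. We obtain tracks $\Gamma_0,\dots,\Gamma_l$, with slopes $q_0\ge\dots\ge q_l$ and levels $m_0>\dots>m_l$. We have $q_1<q_0$ if $l\ge1$, since all limits in the direction $\theta_0$ equal $b_0$. Let $\theta_0<\dots<\theta_k$ be the angles of the distinct slopes.

Let $z_\nu=(x_\nu,y_\nu)$ tend to infinity in a direction $\theta\in(\theta_0,\pi)$. If $x_\nu-\Gamma_i(y_\nu)$ is bounded along a subsequence for some $i$, then $\cot\theta=q_i$, and the limit is a well or a planar front along $\theta$. Otherwise we may assume that each of these differences tends to $\pm\infty$. Let $i$ be the largest index for which the limit is $-\infty$. By Proposition \ref{next} and (T1), $\dist(U,\A_{m_i})<r$ in arbitrarily large discs about $z_\nu$. By Lemma \ref{decay}, the limit is a well of $\A_{m_i}$.

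Between consecutive distinct slopes, and beyond the last one, connectedness shows that this well is a fixed one. This gives (i), with $W(b_j)$ equal to the level of the last track in the direction $\theta_j$. The first track in that direction gives the remaining assertions of (ii). Finally, (iii) follows from Proposition \ref{wake}. \qed

\section{The Relative Action}

Let $\HH=H^1(\R^2,e^{cx}dz;\R^N)$, with norm $\|\cdot\|$, and let $\HH_b=\HH\cap L^\infty$. For a bounded map $V$ and $\phi\in\HH_b$ define
\[
J_V(\phi)=\int_{\R^2}\Big\{\tfrac12|\nabla\phi|^2+G(V,\phi)\Big\}e^{cx}dz,
\]
where $G(V,\phi)=W(V+\phi)-W(V)-\nabla W(V)\cdot\phi$. If $V$ solves \eqref{TW} and $\phi$ has compact support, then $J_V(\phi)$ is the change in the action $\int\{\frac12|\nabla U|^2+W(U)\}e^{cx}$ as $U$ passes from $V$ to $V+\phi$.

Let $u$ be a connection of speed $\kappa$, and let $c>|\kappa|$. Put
\[
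\theta=\arcsin(\kappa/c),\quad n=(\sin\theta,-\cos\theta),\quad\tau=(\cos\theta,\sin\theta),\quad\gamma=c\cos\theta .
\]
The tangent $\tau$ now points forward, and $cx=\kappa s+\gamma t$. The map $Q(z)=u(n\cdot z)$ solves \eqref{TW}. We call it the \emph{planar wave} of $u$.

\begin{definition}
The \emph{threshold} of $u$ is $c(u)=\inf\{c>|\kappa|:\ J_Q\ge0\text{ on }\HH_b\}$.
\end{definition}

Projection and Hardy's inequality in $x$ give $c(u)\le\max\{|\kappa|,2\sqrt\Lambda\}$. With $\tilde\phi(s,t)=\phi(s,t/\gamma)$ we have
\begin{equation}\label{AB}
\gamma J_Q(\phi)=\gamma^2A(\tilde\phi)+B(\tilde\phi),
\end{equation}
where the functionals
\[
A(\tilde\phi)=\frac12\int|\tilde\phi_t|^2e^{\kappa s+t},\qquad B(\tilde\phi)=\int\Big\{\tfrac12|\tilde\phi_s|^2+G(u,\tilde\phi)\Big\}e^{\kappa s+t}
\]
do not depend on $c$. Thus $J_Q\ge0$ exactly when $c\ge c(u)$. For such $c$, Hardy's inequality in $t$ gives
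\[
J_Q(\phi)\ge\frac{c^2-c(u)^2}8\int|\phi|^2e^{cx}.
\]
By \eqref{coer1}, the same bound holds for a well $a$, with $c_a$ in place of $c(u)$. Also $|G|\le C|\phi|^2$ for $|\phi|\le M'$. Combining these facts, we obtain $\delta=\delta(M')>0$ with
\begin{equation}\label{coer2}
J_P(\phi)\ge2\delta\|\phi\|^2\qquad\text{for }\|\phi\|_\infty\le M',
\end{equation}
if $P=Q$ and $c>c(u)$, or if $P$ is a well and $c>c^*$.

The next lemma turns coercivity on distant squares into compactness. Fix $M'$, and for $0<\ell\le\infty$ let $\mathcal B_\ell=\{\phi\in\HH:\|\phi\|_\infty\le M',\ \|\phi\|\le\ell\}$.

\begin{lemma}\label{local}\textbf{(Localization)}
Let $V$ be bounded and $0<\delta\le\frac12$. Suppose that for every $K$ there is a set $\Sigma$ with $\int_\Sigma e^{cx}<\infty$ and the following property: $J_V(\phi)\ge\delta\|\phi\|^2$ for each $\phi\in\mathcal B_{2\ell}$ supported in a square of side $K$ that is not contained in $\Sigma$. Then, for one of these sets,
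\begin{equation}\label{garding}
J_V(\phi)\ge\frac\delta2\|\phi\|^2-C\int_\Sigma|\phi|^2e^{cx}\qquad\text{on }\mathcal B_\ell .
\end{equation}
If moreover $\phi\in\HH_b$, $\phi_k\rightharpoonup\phi$ in $\HH$ and $\phi_k-\phi\in\mathcal B_\ell$, then
\begin{equation}\label{split}
J_V(\phi_k)\ge J_V(\phi)+\frac\delta2\|\phi_k-\phi\|^2+o(1).
\end{equation}
\end{lemma}

\Pf{Lemma \ref{local}}
Consider the translates of a square grid of mesh $K$. By averaging, there is one whose unit neighbourhood carries at most a fraction $4/K$ of $\|\phi\|^2$. Let $\chi$ be the smaller of $1$ and the distance to this grid. Replacing $\phi$ by $\chi\phi$ changes $J_V(\phi)$ and $\|\phi\|^2$ by at most $CK^{-1}\|\phi\|^2$, with $C$ independent of $K$.

The function $\chi\phi$ is a sum of pieces in $\mathcal B_{2\ell}$ supported in the squares of the grid, and $J_V$ is additive on them. For squares inside $\Sigma$ use $G\ge-C|\phi|^2$, and for the others use the hypothesis. Taking $K$ large gives \eqref{garding}.

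For \eqref{split} we split as in \cite{BL}. Put $\psi_k=\phi_k-\phi$. We have
\[
|G(V,\phi+\psi_k)-G(V,\phi)-G(V,\psi_k)|\le C|\phi||\psi_k| .
\]
The sequence $\psi_k$ is bounded in $\HH$ and tends to $0$ in $L^2_{\rm loc}$, so $\int|\phi||\psi_k|e^{cx}\to0$. Hence $J_V(\phi_k)=J_V(\phi)+J_V(\psi_k)+o(1)$. Finally, $\int_\Sigma|\psi_k|^2e^{cx}\to0$, since $\psi_k$ is uniformly bounded and $\Sigma$ has finite weighted measure. Now apply \eqref{garding} to $\psi_k$. \qed

\section{Waves with Prescribed Incoming Fronts}

\begin{theorem}\label{incoming}\textbf{(Existence)}
Assume \eqref{h}. Let $u_1,\dots,u_m$ be connections with speeds $\kappa_1<\dots<\kappa_m$, such that $u_j(+\infty)=b_{j-1}$ and $u_j(-\infty)=b_j$. Let
\[
c>\max\{c^*,c(u_1),\dots,c(u_m)\},
\]
and let $Q_j$ be the planar waves of the $u_j$. Then \eqref{TW} has a bounded solution $U$ such that
\[
U-U_0\to0\quad\text{as }|z|\to\infty,\ x\ge0,\qquad\text{where }U_0=b_0+\sum_{j=1}^m(Q_j-b_{j-1}).
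\]
\end{theorem}

Theorem \ref{fan} then describes $U$ in the half-plane $x<0$. The error made by $U_0$ need not be square integrable against $e^{cx}$, so we cannot minimize relative to $U_0$. We first correct it to an exact solution far ahead. This part is analogous to the construction of entire solutions with merging fronts on the line \cite{MN}, although no comparison argument is available.

\Pf{Theorem \ref{incoming}}
\Step{Step 1. Linear theory.}
Let $X^k=e^{-\beta x}H^k$ and $\LL_j=\Delta+c\partial_x-D^2W(Q_j)$. We claim that $\LL_j:X^2\to X^0$ is invertible for all but finitely many $\beta\in(0,c/2)$.

Drop the index $j$ and put $\vartheta=\beta/c$. Conjugation by $e^{\beta x}$ and the Fourier transform in $t$ turn $\LL_j$ into $L_\vartheta-\nu(\omega)$, $\omega\in\R$, where
\[
L_\vartheta=e^{\vartheta\kappa s}\big(\partial_s^2+\kappa\partial_s-D^2W(u)\big)e^{-\vartheta\kappa s},
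\]
\[
\nu(\omega)=\omega^2+\vartheta(1-\vartheta)\gamma^2-i(1-2\vartheta)\gamma\omega .
\]
Let $\operatorname{Re}\nu\ge0$. At $s=\pm\infty$, the exponents of the system $\phi''+\kappa\phi'-D^2W(u)\phi=\nu\phi$ are $-\kappa/2\pm(\kappa^2/4+\lambda+\nu)^{1/2}$, where $\lambda\ge\mu$ runs through the eigenvalues of the Hessian at the well. At each end, $N$ of them have real part above $\max\{0,-\kappa\}$, and $N$ have real part below $\min\{0,-\kappa\}$. So $L_\vartheta-\nu$ is Fredholm of index zero on $L^2(\R)$, and the dimension of its kernel does not depend on $\vartheta\in[0,1]$.

Since $L_{1/2}$ is self-adjoint, the kernel is nontrivial for only finitely many such $\nu$, all real. But $\nu(\omega)$ is real only for $\omega=0$. Thus $L_\vartheta-\nu(\omega)$ is invertible for every $\omega$, unless $\beta$ belongs to a finite set. An energy estimate bounds the inverse by $C\omega^{-2}$ for large $|\omega|$. Plancherel's theorem and elliptic regularity prove the claim.

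\Step{Step 2. An exact solution far ahead.}
Let $\theta_j=\arcsin(\kappa_j/c)$, $\theta_0=-\pi$ and $\theta_{m+1}=\pi$. Choose smooth functions $\chi_j$ of the polar angle, supported in $(\theta_{j-1},\theta_{j+1})$, with $\sum\chi_j^2=1$ on $[-\pi/2,\pi/2]$. On $\operatorname{supp}\chi_j\cap\{x\ge0\}$, the difference $U_0-Q_j$ and its derivatives are $O(e^{-\e|z|})$ for some $\e>0$. So is the error of $U_0$ in \eqref{TW}. Fix $\beta<\e$ for which all the $\LL_j$ are invertible.

On $\Pi=\{x>T\}$ define
\[
\mathcal Rg=\sum_j\chi_j\LL_j^{-1}(\chi_jg),
\]
where $g$ is extended by zero. This operator is bounded from $X^0(\Pi)$ to $X^2(\Pi)$, uniformly in $T\ge1$. Let $\LL$ be the linearization at $U_0$. The derivatives of $\chi_j$ are $O(1/T)$ on $\Pi$, so $\LL\mathcal R=I+O(1/T)$ on $X^0(\Pi)$. Hence $\LL$ has a uniformly bounded right inverse for large $T$.

The embedding $X^2(\Pi)\subset L^\infty$ is uniform in $T$, and the error of $U_0$ tends to zero in $X^0(\Pi)$ as $T\to\infty$. For large $T$, the contraction principle gives $\psi\in X^2(\Pi)$ such that $U_0+\psi$ solves \eqref{TW} in $\Pi$. Note that $\psi\to0$ at infinity.

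Take a smooth $\zeta\ge0$ with $\zeta=0$ for $x\le0$ and $\zeta=x$ for $x\ge1$. Take a cut-off $\chi$ with $\chi=0$ for $x\le T+1$ and $\chi=1$ for $x\ge T+2$. Set
\[
V(x,y)=U_0(\zeta(x),y)+\chi(x)\psi(x,y),\qquad f=\Delta V+cV_x-\nabla W(V).
\]
Then $V$ is bounded and Lipschitz. Moreover $f=0$ for $x\ge T+2$, and $f\in L^2(e^{cx}dz)$.

\Step{Step 3. Minimization.}
Fix $M''\ge\max\{M,\sup|V|\}$. We minimize
\[
I(\phi)=J_V(\phi)-\int f\cdot\phi\,e^{cx}\qquad\text{over }\{\phi\in\HH:|V+\phi|\le M''\}.
\]
Given $K$, let $\Sigma=\{x\le T',\ |y|\le T'\}$ with $T'$ large. On any square of side $K$ not contained in $\Sigma$, the map $V$ is uniformly close to some $P\in\{Q_1,\dots,Q_m,b_0,b_m\}$. Since $|G(V,\phi)-G(P,\phi)|\le C|V-P||\phi|^2$, estimate \eqref{coer2} shows that Lemma \ref{local} applies with $M'=2M''$ and $\ell=\infty$.

By \eqref{garding}, $I(\phi)\ge\frac\delta2\|\phi\|^2-C\|\phi\|-C$. By \eqref{split}, a weak limit $\phi$ of a minimizing sequence is a minimizer. Put $U=V+\phi$. A compactly supported change in $\phi$ changes $I$ by the same amount as it changes the action of $U$. By projection, $U$ minimizes the action under all such changes, with no constraint. So $U$ solves \eqref{TW}. Finally, $\phi$ is Lipschitz and belongs to $\HH$, so it tends to $0$ at infinity in $\{x\ge0\}$. \qed

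\section{Travelling Triple Junctions. Selection of the Speed}

We now specialize to three wells:
\begin{equation}\tag{h$^*$}\label{h*}
\begin{array}{l}
\text{$W\in C^\infty(\R^N)$, and $\nabla W(u)\cdot u>0$ for $|u|\ge M$. There are three}\\
\text{nondegenerate local minima with $W(a_1)\ge W(a_2)\ge W(a_3)$ and}\\
\text{$W(a_1)>W(a_3)$. At all other critical points $W>W(a_1)$.}
\end{array}
\end{equation}
Then \eqref{h} holds with $\A=\{a_1,a_2,a_3\}$.

\begin{definition}
A bounded solution $U$ of \eqref{TW} is a \emph{travelling triple junction} if three rays from the origin, its \emph{legs}, divide the plane into open sectors $S_1,S_2,S_3$ with the following properties.
\begin{enumerate}
\item $U(Rz)\to a_i$ as $R\to\infty$, locally uniformly for $z\in S_i$ off the negative $x$-axis.
\item For $i\ne j$, some limit of $U$ in the direction of the leg between $S_i$ and $S_j$ is constant along that leg, and its profile is a connection joining $a_i$ and $a_j$.
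\end{enumerate}
\end{definition}

In particular $U(R\,\cdot)\to\sum a_i\mathbf 1_{S_i}$ in $L^1_{\rm loc}$.

\begin{theorem}\label{junction}\textbf{(Existence of travelling triple junctions)}
Assume \eqref{h*}. A travelling triple junction exists if and only if there are connections $u_{12}$ and $u_{13}$ joining $a_1$ to $a_2$ and to $a_3$. In that case, for every
\[
c>\max\{c^*,c(u_{12}),c(u_{13})\},
\]
and in particular for every $c>2\sqrt\Lambda$, there is a junction of speed $c$ with two forward legs carrying $u_{12}$ and $u_{13}$, and one backward leg.
\end{theorem}

Necessity is part of the definition. The condition is not automatic, as the scalar examples of \cite{FM} show. The content of the theorem is that there is no other obstruction.

\Pf{Theorem \ref{junction}}
Orient the connections so that $u_{1j}(+\infty)=a_1$. By \eqref{ham}, their speeds satisfy $\kappa_{12}\ge0$ and $\kappa_{13}>0$. They are at most $c^*\le2\sqrt\Lambda$, by Theorem \ref{half}(b).

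Apply Theorem \ref{incoming} to $u_1(s)=u_{12}(-s)$ and $u_2=u_{13}$. The reflection does not change the threshold. In the right half-plane, the resulting solution has the phases $a_2,a_1,a_3$ from bottom to top, separated by the two given connections.

Now use Theorem \ref{fan}. No well lies below $a_3$, so $U$ tends to $a_3$ all the way from the upper leg to the negative axis. By (iii), the last well in the lower half-plane has the same depth as $a_3$.

If $W(a_2)>W(a_3)$, there is therefore exactly one further ray, and it lies in the open third quadrant. By (ii), it carries a front that invades $a_2$ and leaves behind $a_3$. This is the third leg.

If $W(a_2)=W(a_3)$, there is no further ray, and the third leg is the negative axis. By \eqref{slice}, there are $x_k\to-\infty$ for which the slices $U(x_k,\cdot)$ have bounded energy in the cone $K$. Hence the set of $y$ in the slice where $\dist(U(x_k,y),\{a_2,a_3\})\ge r$ is covered by a bounded number of unit intervals. They all lie at heights $o(|x_k|)$. After extraction they form finitely many clusters, of bounded length and at diverging mutual distances. One of the clusters has $a_2$ below it and $a_3$ above it. By Theorem \ref{fan}(iii), the limit of $U$ at that cluster is a stationary connection between these two wells. \qed

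\medskip
At these junctions two interfaces merge, and the speed is a free parameter. The situation changes when the deepest phase runs \emph{along} an existing front and splits it. Call a front $u$ of speed $\kappa$ \emph{stable} if
\[
\int_\R\big\{|\phi'|^2+D^2W(u)\phi\cdot\phi\big\}e^{\kappa s}ds\ge0\qquad\text{for all }\phi\in C_c^\infty(\R).
\]

\begin{theorem}\label{selected}\textbf{(The junction with a selected speed)}
Assume \eqref{h*} with $W(a_1)>W(a_2)>W(a_3)$. Let $u$ be a stable front that invades $a_1$ and leaves behind $a_2$, and suppose that no front between these two wells is faster. Assume that
\begin{equation}\label{pushed}
c(u)>c^* .
\end{equation}
Then, for $c=c(u)$, there is $\phi\in\HH_b$, $\phi\ne0$, with
\[
J_Q(\phi)=\min_{\HH_b}J_Q=0 .
\]
The map $U=Q+\phi$ is a travelling triple junction. It has one forward leg, which carries $u$, and two backward legs, along which $a_3$ invades $a_1$ and $a_2$. For no other speed does $J_Q$ have a nonzero minimizer.
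\end{theorem}

\Pf{Theorem \ref{selected}}
Translating $\phi$ by $h\tau$ multiplies both $J_Q(\phi)$ and $\|\phi\|^2$ by $e^{\gamma h}$. So $J_Q$ is unbounded below if $c<c(u)$. If $c>c(u)$, it is positive except at $0$. This proves the last assertion. Let $c=c(u)$ from now on. Then $c>c^*\ge\kappa$, so that $\gamma>0$, and $J_Q\ge0$.

\Step{Step 1. A minimizing sequence.}
Take $\gamma_k\uparrow\gamma$. By the definition of $c(u)$, there are compactly supported functions $\tilde\phi_k$ with $\gamma_k^2A(\tilde\phi_k)+B(\tilde\phi_k)<0$. By projection we may assume $|u+\tilde\phi_k|\le M$. By \eqref{AB}, the corresponding functions $\phi_k$ satisfy
\[
0\le J_Q(\phi_k)\le\tfrac12(1-\gamma_k^2/\gamma^2)\|\phi_k\|^2 .
\]
After a translation along $\tau$ we have $\|\phi_k\|=1$ and $J_Q(\phi_k)\to0$. Pass to a subsequence with $\phi_k\rightharpoonup\phi$.

\Step{Step 2. Compactness.}
We check the hypothesis of Lemma \ref{local} for $V=Q$, $M'=2M$ and $\ell=2$. Given $K$, let $\Sigma=\{|s|\le T,\ t\le T'\}$ with $T'\gg T\gg K$. This set has finite weighted measure.

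If a square of side $K$ has a point with $|s|>T$, then $Q$ is close to a well on it, and \eqref{coer2} applies because $c>c^*$. On any other square not contained in $\Sigma$, the weight $e^{cx}$ exceeds a number $\Theta$ that is as large as we please. Let $\psi\in\mathcal B_4$ be supported in such a square. By stability and Hardy's inequality,
\[
\int\big\{|\nabla\psi|^2+D^2W(Q)\psi\cdot\psi\big\}e^{cx}\ge\int|\psi_t|^2e^{cx}\ge\frac{\gamma^2}4\int|\psi|^2e^{cx}.
\]
So the quadratic part of $J_Q$ is coercive, with a constant independent of $K$. By Sobolev's inequality, the remainder is at most
\[
C\int|\psi|^3e^{cx}\le C_K\Theta^{-1/2}\|\psi\|^3,
\]
and can be absorbed. The hypothesis is verified.

Since $J_Q(\phi)\ge0$, inequality \eqref{split} gives $\|\phi_k-\phi\|\to0$ and $J_Q(\phi)=0$. Thus $\phi$ is a nonzero minimizer, and $U=Q+\phi$ is a bounded solution of \eqref{TW}. As before, $\phi\to0$ at infinity in $\{x\ge0\}$.

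\Step{Step 3. The wake.}
Let $\theta=\arcsin(\kappa/c)\in(0,\pi/2)$. Then $U$ tends to $a_1$ in $(-\pi/2,\theta)$ and to $a_2$ in $(\theta,\pi/2)$. Apply Theorem \ref{fan} in both half-planes.

Suppose that there were no ray with angle in $(\theta-\pi,-\pi/2)$. Then $U$ would tend to $a_1$ in the sector $(\theta-\pi,\theta)$, which is the half-plane $\{n\cdot z>0\}$. By Theorem \ref{half}(a), $\phi$ would depend on $s$ alone. This is impossible for a nonzero element of $\HH$.

So the first ray in the lower half-plane has its angle in $(\theta-\pi,-\pi/2)$. The fronts along it have speed greater than $c\sin\theta=\kappa$. By the choice of $u$, those that invade $a_1$ must leave behind $a_3$. By Theorem \ref{fan}(ii), the next sector is filled with $a_3$, and it extends to the negative axis. By (iii), the last well in the upper half-plane is $a_3$ too. Hence there is exactly one ray in the second quadrant, and along it $a_3$ invades $a_2$. \qed

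\begin{remark}
When $W(a_2)>W(a_3)$, the negative $x$-axis lies inside $S_3$ in both theorems. By \eqref{slice}, every limit in that direction is either $a_3$ or a stationary solution homoclinic to $a_3$. If there is no such homoclinic, the convergence to $a_3$ holds on the axis as well. We do not exclude a trailing homoclinic in general. Nor do we address the uniqueness or stability of the junctions, or the structure of waves with $c\le c^*$.
\end{remark}

\section{Appendix}

\noindent\textbf{On the criterion \eqref{pushed}.}
Let $W_0\ge0$ be smooth, with $\nabla W_0(u)\cdot u>0$ for large $|u|$, and let it vanish exactly at three nondegenerate minima $a_i$. Let $\sigma_{ij}$ be the distance from $a_i$ to $a_j$ in the metric $\sqrt{2W_0}\,|du|$. Assume the strict triangle inequalities. Take $W_1\in C_c^\infty(\R^N)$ equal to a constant $h_i$ near $a_i$, with $h_1>h_2>h_3$, and write $h_{ij}=h_i-h_j$. For small $\e>0$, the potential $W=W_0+\e W_1$ satisfies \eqref{h*}.

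\begin{proposition}\label{young}
Suppose that, for some $\bar c>\max_{i<j}h_{ij}/\sigma_{ij}$,
\begin{equation}\label{Y}
\sqrt{\bar c^2\sigma_{13}^2-h_{13}^2}+\sqrt{\bar c^2\sigma_{23}^2-h_{23}^2}<\sqrt{\bar c^2\sigma_{12}^2-h_{12}^2}.
\end{equation}
Then, for small $\e$, there is a front $u$ satisfying all the hypotheses of Theorem \ref{selected}, and $c(u)\ge\e\bar c$.
\end{proposition}

Equality in \eqref{Y} is Young's law, the balance of surface tensions, for three straight fronts translating together. If the tensions are equal, as for $W_0(u)=|u^3-1|^2$ on $\mathbb C$, then \eqref{Y} can be met whenever $h_{23}>h_{12}$: take $\bar c$ slightly above $h_{13}/\sigma_{13}$.

\Pf{Proposition \ref{young}}
\Step{Step 1. The fronts.}
By \eqref{ham}, a front that invades $a_i$ and leaves behind $a_j$ satisfies $\kappa\int|u'|^2=\e h_{ij}$ and $\frac12|u'|^2\ge W_0(u)-C\e$. Hence
\begin{equation}\label{length}
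\int|u'|^2\ge\int\sqrt{2(W_0(u)-C\e)_+}\,|u'|\ge\sigma_{ij}-o(1).
\end{equation}
Since a positive $c_a$ is the speed of a front, we get $c^*<\e\bar c$ for small $\e$.

Choose a small ball $B$ about $a_3$ such that every path from $a_2$ to $a_1$ that meets $B$ is longer than $\sigma_{12}$ by a fixed amount. Let $\hat W=W+g$, where $0\le g\in C_c^\infty(B)$ is fixed and $g(a_3)>0$. Testing $E_\kappa$ with a nearly optimal transition from $a_2$ to $a_1$ shows that the speed $\hat c_{a_1}$ for $\hat W$ is at least $\e(h_{12}/\sigma_{12}-o(1))$.

Let $u$ be a minimizing front for $\hat W$ with this speed. It is stable, and it leaves behind $a_2$, the only lower critical point of $\hat W$. By the argument of \eqref{length}, it avoids $B$ and $\int|u'|^2\to\sigma_{12}$. So $u$ is a stable front for $W$, and $\kappa/\e\to h_{12}/\sigma_{12}$. A faster front for $W$ between the same wells would also avoid $B$. It would then be a front for $\hat W$, contrary to Theorem \ref{half}(b).

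As $\int|u'|^2\to\sigma_{12}$, there is $r'<r$ with the following property for small $\e$. The front stays in $B_r(a_2)$ until its last visit to $\bar B_{r'}(a_2)$, and stays in $B_r(a_1)$ after its next visit to $\bar B_{r'}(a_1)$. Indeed, any further excursion would add a fixed amount to \eqref{length}. Between these two times $|u'|$ is bounded below, so they are a bounded distance apart. Translate $u$ so that one of them is $0$. By Lemma \ref{decay}, $u$ then converges to its end states exponentially, uniformly in $\e$.

\Step{Step 2. A competitor.}
Let $c=\e\bar c$. Consider a transition layer of energy $\sigma$ per unit length, localized uniformly in $\e$ along the ray $\{y=m|x|,\ x<0\}$, with $a_i$ above it and $a_j$ below it. Measure its action in $\{x<0\}$ relative to that of the two pure phases separated by the axis. After multiplication by $c$, the result is
\[
\sigma\sqrt{1+m^2}-m\,h_{ij}/\bar c+o(1).
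\]
For $\sigma=\sigma_{ij}$, the minimum of the leading term is $\bar c^{-1}(\bar c^2\sigma_{ij}^2-h_{ij}^2)^{1/2}$. It is attained when $m/\sqrt{1+m^2}=h_{ij}/(\bar c\sigma_{ij})$. By Step 1, $Q$ is such a layer, with $a_2$ above and $a_1$ below, and its energy and slope converge to these optimal values.

Let $\bar V=Q$ for $x\ge0$. For $x\le-1$, let $\bar V$ have the phases $a_2,a_3,a_1$ from top to bottom. Separate them by two layers with the optimal slopes and with fixed, nearly optimal profiles that are constant outside a bounded interval. The upper slope is positive and the lower one negative, so the layers overlap only in a bounded region. Interpolate linearly for $-1\le x\le0$.

The overlap and the interpolation contribute $O(1)$ to the action. Also $\bar V-Q\in\HH_b$, and $J_Q(\bar V-Q)$ is the difference of the two actions. By \eqref{Y}, $cJ_Q(\bar V-Q)<0$ for small $\e$. Hence $c(u)\ge\e\bar c>c^*$. \qed

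\end{document}
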